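# On the spectral gaps of smooth periodic media in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$, a second-order periodic elliptic operator on $\mathbb R^d$ with real $C^\infty$ coefficients and infinitely many spectral gaps is constructed. Thus the Bethe–Sommerfeld conjecture fails for smooth variable leading coefficients.

## 1. Introduction

Kuchment and Post [KP] showed that the quantum graph model of graphene has exactly the gaps of a Hill operator, and so typically infinitely many. Such behavior is common on graphs (e.g., [ET]). A medium that fills the space is expected, according to the Bethe–Sommerfeld conjecture, to have only finitely many gaps. For $-\Delta+V$ with smooth periodic $V$, this was proved in all dimensions $d\ge2$ by Parnovski [Pa], following work of Popov, Skriganov, Dahlberg, Trubowitz, Helffer, Mohamed and others. Parnovski and Sobolev [PS] covered all smooth lower-order perturbations.

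These results do not reach variable leading coefficients, which occur in acoustics, photonics and geometry (see [Ku, Section 6.1.3]). Any finite number of gaps can then be created (e.g., [Po]). Recently Ammari, Gao and Qiu [AGQ] obtained infinitely many gaps for planar divergence-form operators with bounded measurable coefficients, and announced a similar result for the Maxwell operator. They conjectured that in both settings continuity of the coefficients restores finiteness.

In this paper we show that for scalar operators in dimensions $d\ge3$ even infinite smoothness does not restore it. Namely, *there are operators $\Delta_g+V$ and $-\operatorname{div}A\nabla$ on $\mathbb R^d$, with real periodic $C^\infty$ coefficients, whose spectra have infinitely many gaps* (Theorem 6.1).

The difficulty is that a gap at frequency $\lambda$ must be opened by a $C^\infty$-small perturbation, while about $\lambda^{d-1}$ waves cross each cell. Our medium contains a network of thin tubes cut out of the round sphere. They carry highly degenerate, almost exact eigenfunctions, much like the loop states of [KP]. At resonance, these states amplify an extremely weak perturbation into a strong one of small rank. We show that such a perturbation can open a gap, and that it leaves enough of the tubes intact to be used again.

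Several ideas are borrowed. Resonant opening of gaps goes back at least to [SA]. Rokhlin towers were used to open gaps of ergodic operators in [ABD]. Insulating the cells and adding gaps one at a time is also the outer scheme of [AGQ]. That fine structure can imitate non-local operators is known in homogenization [CS]. The immersion in Section 2 is the one of Kirby's torus trick [Ki].

Section 2 describes the medium. Section 3 opens a gap by an abstract perturbation of small rank. Sections 4 and 5 realize this perturbation, first by means of the tube states and then by a potential. The results are collected in Section 6, and the last section contains remarks.

## 2. The medium and its operators

Throughout, $d\ge3$, "periodic" means $\mathbb Z^d$-periodic, and $\Delta_g\ge0$. The *wall* is the union of the faces of the unit lattice cubes.

### 2.1. Tubes

A *tube* is an isometric immersion into $(\mathbb R^d,g)$ of the closed $W$-neighborhood of a great circle, the *axis*, of the unit sphere $S^d$. The *width* of another great circle is its largest distance from the axis. Consider a periodic family of tubes, finite modulo $\mathbb Z^d$. For $r\le W$, let $U_r$ be the union of the images of the open $r$-neighborhoods of the axes. Let $\mathcal Z_r$ be the set of unit covectors along the images of the circles of width at most $r$.

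**Lemma 2.1.** *There are a smooth periodic metric $g$ and such a family of tubes, with $W=1000w$ and $w$ small, such that:*

1. *Overlapping parts of tubes have almost orthogonal axes. Each tube has a stretch that avoids all overlaps and the wall.*
2. *$\partial U_r$ is connected for $w/2\le r\le w$.*
3. *A geodesic outside $\mathcal Z_w$ leaves $\overline U_w$ at arbitrarily large positive and negative times.*
4. *A geodesic starting on the wall meets $U_{w/2}$ in both time directions.*
5. *The closed geodesics of the torus outside $\mathcal Z_W$ form a null set.*

*Proof.* Put $D=10^4dW$. In $\mathbb R^{d-1}$ there is a periodic $D$-separated set such that every segment of length $Cw$ passes within $w/8$ of it. Indeed, take a sparse Poisson process on a torus of side $Lw$, and keep the points with no neighbor within $D$. A given segment of length $Lw/2$ is missed with probability $O(e^{-cL})$, and it suffices to test polynomially many segments.

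For each coordinate direction in $\mathbb R^d$, draw the parallel lines through such a set, and give every line a parallel twin at distance $10W$. Every segment of length $Cw$ now passes within $w/8$ of a line. At intervals $O(w)$, each pair of twins has *free places*, at distance at least $100W$ from all other lines.

A neighborhood of the wall in the torus is open and parallelizable, so it immerses in $\mathbb R^d$ [Hi]. Pull the lines back by the immersion. Let $G$ be a smaller closed neighborhood of the wall, so thin that near the center of each face one family of lines crosses it from side to side. Take $w$ much smaller than the thickness of $G$. Cut the pairs at the free places, keep the portions that come within $100W$ of $G$, and rejoin consecutive ones. This gives finitely many pairs of *pieces*, whose ends are free and lie outside $G$.

Compose the immersion with a strong contraction and the inverse gnomonic projection, and pull back the round metric. The pieces become geodesics, and every geodesic near $G$ is very short, since it develops into a small ball. Rescale $w$ and $W$ accordingly.

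Close each pair of twin pieces into a tube by two *handles*, one at each end. Each handle has length close to $\pi$ and is placed in the corresponding cube outside $G$. The resulting axis is contractible. Since $d\ge3$, the handles can be made disjoint, except for orthogonal crossings that link all the handles of a cube into a chain. We place the crossings so that no two crossings or pieces of a tube contain antipodal points. The metric of curvature one is now defined near the set $F$, the union of $G$ and the tubes. Extend it to the torus.

Claims (1) and (4) hold by construction. The set $U_r$ is connected, because pieces join adjacent cubes. Its complement is connected too. Indeed, overlaps are isolated and involve at most $d$ cylinders, and from any point outside these cylinders there is a direction in which none of the distances to their axes decreases. Unicoherence of $\mathbb R^d$ gives (2).

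A half-geodesic that stays in $F$ must run along a handle, and therefore along a whole tube. Its distance from the axis is maximal at two antipodal points, one of which is away from the crossings and pieces. Hence it belongs to $\mathcal Z_W$. The same argument proves (3).

Finally, multiply $g$ by $\exp\sum t_j\chi_j$, where $t_j\in[0,1]$ and the $\chi_j$ are small functions with dense span in $C_c^\infty(\mathbb T^d\setminus F)$. A closed geodesic outside $\mathcal Z_W$ leaves $F$, so its return map has a non-zero derivative in some $t_j$. By Fubini's theorem, (5) holds for almost all $(t_j)$. ∎

### 2.2. Conventions

We put
$$\lambda^2=\ell(\ell+d-1),\quad \ell\to\infty,\qquad \sigma=\frac1{1600d},\qquad \rho=\lambda^{-8\sigma},\qquad \varepsilon=\exp(-\lambda^{1-2\sigma}).$$
A quantity is *tempered* if it is $O(\lambda^C)$ for some $C$, and *negligible* if it is $O(\lambda^{-\infty})$. The sign $\approx$ means equality up to a negligible error. Constants never depend on $\lambda$ or on the quasimomentum. Norms of Bloch functions are taken over a period.

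We use the semiclassical calculus with $h=1/\lambda$ and symbols varying on scales at least $\lambda^{-2/5}$, including elliptic parametrices and Egorov's theorem [Zw]. We also need the following standard facts.

**(F1)** Let $0\le\chi\le1$ be such a cutoff on $\mathbb R^{2n}$. The spectral subspace of $\operatorname{Op}\chi$ above $1/2$ is microlocalized on $\operatorname{supp}\chi$. Up to negligible errors, it contains all functions microlocalized where $\chi=1$. Its dimension lies between $c\lambda^n\operatorname{vol}\{\chi=1\}$ and $C\lambda^n\operatorname{vol}\operatorname{supp}\chi$.

**(F2)** Along a segment of a bicharacteristic, a self-adjoint operator of real principal type is microlocally unitarily equivalent to $hD_t$. Its microlocal solutions correspond to functions of the $d-1$ transversal variables, and the flux corresponds to their scalar product [SZ].

**(F3)** Let $B$ be a self-adjoint operator of order zero on $S^d$. Its compression to the harmonics of degree $\ell$ is a Toeplitz operator on the space of great circles, whose symbol is the average of that of $B$ [We]. Fact (F1) holds for such compressions, with $n=d-1$. If all the averages are positive, then $\Delta-\lambda^2+B$ has a uniformly bounded inverse, which preserves microlocalization near flow-invariant sets.

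**(F4)** A spherical harmonic of degree $\ell'\asymp\lambda$ and angular momentum $m$ along the axis is microlocally exponentially small away from the corresponding joint level set of the symbols [Ma].

### 2.3. Flat states

Below, "Gevrey" refers to the order $(1-\sigma/2)^{-1}$. Fix a smooth periodic $V_0\ge0$, Gevrey on the tubes, that vanishes exactly on $\overline U_w$. Transfer it from a tube to $S^d$ and extend it by zero. By Lemma 2.1(3), its averages over circles of width at least $3w/2$ are at least some $4c_0>0$.

A smooth real periodic $V$ is *admissible* if it is Gevrey on the tubes, vanishes on $U_r$ for some $r>w/2$, and satisfies $\|V-V_0\|_\infty<c_0$. We write
$$H=\Delta_g+V,\qquad P=H-\lambda^2.$$

Given $W'\in(3W/4,W)$, transfer $V$ from the $i$th tube to $S^d$. Keep it unchanged up to a distance slightly larger than $W'$ from the axis, and then interpolate it, in the Gevrey class, to a large constant. This gives a model $P_i$ of $P$ on the sphere.

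Choose a real symmetric operator $Z_i$ of order zero with non-negative symbol. We take it supported in the stretch from Lemma 2.1(1), microlocalized near $\mathcal Z_{5w}$, and with averages at least $4c_0$ on $\mathcal Z_{2w}$. Then (F3) applies to $P_i+Z_i$. Let $Z$ be the periodic sum of the $Z_i$, and put
$$\hat P=P+Z .$$

**Lemma 2.2.**

1. *If $f$ is microlocalized near the part of $\mathcal Z_{W'}$ in one tube, then $f\approx\hat Pp$, where $p$ is tempered and microlocalized near the same circles.*
2. *Let $K$ be compact and $O$ open. Suppose that every geodesic from $K$ outside $\mathcal Z_{W/2}$ meets $O$. Then every $f$ supported in $K$ satisfies $f\approx\hat Pp+f'$. Here $p$ has uniformly bounded support, $f'$ is supported in $O$ and microlocalized near unit covectors outside $\mathcal Z_{W/2}$, and both are tempered.*

*Proof.* The first claim is (F3). For the second, split $f$ microlocally. The elliptic part is removed by a parametrix, and the part near $\mathcal Z_{3W/4}$ by (1). Transport the rest into $O$ by (F2), and cut the solution off there. ∎

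**Lemma 2.3.** *Up to $O(\exp(-\lambda^{1-\sigma}))$, a normalized eigenfunction of $P_i$ with eigenvalue $|\mu|\le c_0$ is a combination of harmonics with*
$$|\ell'-\ell|\le w^3\ell,\qquad |m|\ge\ell\cos3w .$$

*Proof.* Let $I$ be the set of indices with $|\ell'-\ell|\le w^3\ell/2$ and $|m|\ge\ell\cos(5w/2)$. The compression of $P_i-\mu$ to the complementary indices has a bounded inverse. For $\ell'\neq\ell$ this follows from the spacing of the eigenvalues. For $\ell'=\ell$ it follows from (F3), since the circles concerned have width at least $3w/2$.

Conjugate by $e^{\omega(\ell',m)}$, where $\omega$ vanishes on $I$, equals $\lambda^{1-\sigma}$ outside the set in the statement, and has Lipschitz constant $O(\lambda^{-\sigma})$. The component of degree $j$ of the potential has size $O(\exp(-cj^{1-\sigma/2}))$ and shifts the indices by at most $j$. So the conjugation changes $P_i$ by $o(1)$. The inverse remains bounded, and the weighted eigenfunction is $O(1)$. ∎

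Cut these eigenfunctions off at distance $10w$ from the axis and transplant them into the tubes. We call the results, and their Bloch sums, *flat states*, and denote their span by $\mathcal E$. By (F4), they satisfy their eigenvalue equations for $P$ up to $O(\varepsilon^{3})$. They are orthonormal up to negligible errors, since different tubes are disjoint in phase space.

## 3. Opening a gap by a perturbation of small rank

Let $V$ be admissible and vanish on $U_{r_0}$, where $r_0\le w$. Fix radii $w/2<r_2<r<r_1<r_0$ and a connected periodic neighborhood $\Omega$ of $\partial U_r$ with
$$\overline\Omega\subset U_{r_1}\setminus\overline U_{r_2}.$$
Let $\chi\ge0$ be a periodic Gevrey cutoff, equal to $0$ on $U_{r_1}$ and to $1$ outside $U_{r_0}$.

By Lemmas 2.1(3) and 2.2 and duality, periodic functions satisfy
$$\|u\|\le\lambda^C\bigl(\|(\hat P+t_0\chi)u\|+\|\chi u\|\bigr),\qquad 0\le t_0\le1/\lambda .$$
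Hence the periodic eigenvalues of $\hat P+t_0\chi$ that lie within $\lambda^{-C'}$ of zero increase with speed at least $\lambda^{-C'}$. Their number is tempered, so for some $t_0$ the operator has a tempered inverse on periodic functions. **From now on, $t_0\chi$ is included in $V$.**

We will use this argument again. If symmetric matrices $A(t)$ of tempered size satisfy $A'(t)\ge\lambda^{-C}$ on $[1,2]$, then $A(t)^{-1}$ is tempered outside a set of measure $o(1)$. We then say "for most $t$".

### 3.1. Bordered systems

A *system* consists of a periodic list $v$ of real *sources* and a real symmetric periodic matrix $M$. The supports of the sources and the range of $M$ are uniformly bounded. Their norms, and the number of sources per period, are tempered. The system is *stable* if, for all quasimomenta,
$$\|u\|+|z|\le\lambda^C\bigl(\|\hat Pu+vz\|+|v^*u+Mz|\bigr).\tag{3.1}$$
Stability survives negligible changes and the following two operations.

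**(O1)** If $v=\hat Pp+v'$, substituting $u-pz$ for $u$ replaces $v$ by $v'$ and $M$ by $M-p^*v-v^*p+p^*\hat Pp$.

**(O2)** Variables with zero sources can be eliminated by a Schur complement, if their block of $M$ is a direct sum of finite matrices with tempered inverses.

**Proposition 3.1.** *There are finitely many hypersurfaces in $\Omega$, modulo periods, such that for every $\theta>0$ and all large $\lambda$ there is a stable system with the following properties.*

1. *The sources are supported in $\Omega$ and microlocalized near unit covectors outside $\mathcal Z_{W/2}$.*
2. *All but $O(\lambda^{d-1-1/50})$ variables per period are "main" variables. These split into groups, with no entries of $M$ between different groups.*
3. *The sources of a group lie in a ball of radius $C\rho$ centered on one of the hypersurfaces. Any such ball meets the sources of at most $C\theta(\rho\lambda)^{d-1}$ main variables. Here $C$ does not depend on $\theta$.*

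The proof occupies the rest of the section.

### 3.2. Sections

**Lemma 3.2.** *There are finitely many hypersurfaces in $\Omega$ such that for every $\theta>0$ one can find $W'<W$, a time $T$, and a periodic, time-reversal invariant section $\mathcal B=\mathcal B_0\cup\mathcal B_1$ of the geodesic flow, with piecewise smooth boundary and the following properties.*

1. *$\mathcal B_0$ consists of one cross-section of $\mathcal Z_{W'}$ in each tube.*
2. *$\mathcal B_1$ is disjoint from $\mathcal Z_{W'}$, lies over the hypersurfaces, and has fibers of measure at most $C\theta$.*
3. *Every geodesic from the wall meets $\mathcal B$ within time $T$ in both directions.*

*Proof.* We work on the torus. By Lemma 2.1(3),(4), a geodesic from the wall outside $\mathcal Z_{w}$ passes through $\Omega$ in both directions. By compactness, those outside the interior of $\mathcal Z_{3W/4}$ meet a finite union $\Sigma$ of small open sections over $\Omega$, at times bounded away from zero. Give each section a second hypersurface slightly downstream, and use the two intersection points as coordinates. We take all hypersurfaces in general position with respect to each other and to the wall.

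Choose $W'$ so that $\Sigma\cap(\mathcal Z_W\setminus\mathcal Z_{W'})$ has flux measure less than $\theta^2$. Outside $\mathcal Z_W$, the return map to $\Sigma$ is defined almost everywhere and is aperiodic, by Lemma 2.1(5). Rokhlin's lemma gives a set of measure less than $\theta^2$ that almost every such orbit visits infinitely often in both directions. Cover the closure of the first set, the second set, and the exceptional null set by an open set of measure less than $3\theta^2$. By compactness, finitely many coordinate boxes in it, together with $\mathcal B_0$, satisfy (3).

The points of the first hypersurfaces over which these boxes have fibers of measure more than $\theta$ form a set of measure $O(\theta)$. Move that part of the boxes to the second hypersurfaces, where its fibers have measure $O(\theta)$. Finally, remove $\mathcal Z_{W'}$ and add the time reversal. ∎

Subdivide $\mathcal B$ by a grid of mesh $\rho$. Call a covector *singular* if it lies on the boundary of a grid cell, is tangent to a face or to a base hypersurface of $\mathcal B$, or lies over the intersection of two of these. Let $\mathfrak S$ be the flow-out of the singular covectors for time $10T$. Its $\delta$-neighborhood has Liouville measure $O(\delta/\rho)$.

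Consider the geodesic segments that join consecutive hits of $\mathcal B$ and cross the wall. After $\mathfrak S$ is removed, they fall into connected families, which we call *blocks*. The segments of a block cross the same faces in the same order, and each end of the block lies in one grid cell. Time reversal pairs distinct blocks. We keep one block of each pair.

### 3.3. Beams and mirrors

For each block, apply (F1) to a cutoff that vanishes within $\lambda^{-1/10}$ of its boundary and equals one beyond $3\lambda^{-1/10}$. By (F2), the resulting space, of dimension $n$, gives microlocal solutions of $\hat P\psi=0$ along the block. Their real and imaginary parts form a row $\Psi$ of $2n$ *beams*.

On the support of the beams, all crossing angles and all distances between crossings are at least $c\lambda^{-1/10}$. Put a *station* just after the start of the block, just before its end, and on both sides of each wall crossing. A station is a step function $\zeta$ along the beams. It rises from $0$ to $1$ at distances between $\lambda^{-3/10}$ and $2\lambda^{-3/10}$ from the relevant hypersurface. Its sources are $v=[\hat P,\zeta]\Psi$. They pair negligibly with the beams of other blocks. All identities in the rest of this section are understood up to negligible errors.

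We normalize the flux so that
$$v^*\Psi=J=\begin{pmatrix}0&-I\\ I&0\end{pmatrix}.$$
Since $\zeta^2$ is also a step function, we have $v^*\zeta\Psi=M_0+J/2$ with $M_0$ symmetric. Given $u$ and the variable $z$ of the station, define the amplitudes $a_-$ before it and $a_+$ after it by
$$a_--a_+=z,\qquad \tfrac12J(a_-+a_+)=v^*u+M_0z .\tag{3.2}$$
Pairing the first equation of a system with $(\zeta-\zeta')\Psi$ gives a *conservation law*. The amplitude $a_+$ at one station equals the amplitude $a_-$ at a later one, provided the sources in between are orthogonal to $\Psi$.

For $t\in[1,2]$, put $m(t)=\operatorname{diag}(tI/2,\,-I/(2t))$, so that $m'(t)\ge1/8$. A *mirror* is a station with the matrix $M_0+m(t)$. By (3.2), its equation says exactly that
$$a_-\in L_-=\{(y,ty)\},\qquad a_+\in L_+=\{(y,-ty)\}.\tag{3.3}$$

### 3.4. Proof of Proposition 3.1

*Step 1: an opaque wall.* Cover the $\lambda^{-99/100}$-neighborhood of the wall periodically by cubes of side $c/\lambda$. Let $b$ be the list of their normalized indicator functions. Give them variables $s$ and the matrix $-\kappa^{-1}I$, where $\kappa=Ct\lambda^2$. Eliminating $s$ adds the barrier $\kappa bb^*$ to $\hat P$. Let $\mathcal S_0$ be the system formed by this barrier and by mirrors at *all* stations.

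At quasimomentum zero, the Schur complement $M(t)-v^*\hat P^{-1}v$ has derivative at least $c\lambda^{-2}$. So (3.1) holds there for most $t$.

By the Poincaré inequality, the form of $\hat P+\kappa bb^*$ is at least $\lambda^2$ on the barrier. An Agmon estimate shows that $u$ is $O(\exp(-c\lambda^{1/100}))\|u\|$ in the middle of the barrier, up to a tempered multiple of the data. We can therefore cut $u$ off there and extend it periodically from one cell. This proves (3.1) for every quasimomentum, so $\mathcal S_0$ is stable.

*Step 2: letting the beams through.* Leave unchanged the $O(\lambda^{d-1-9/100})$ cubes per period that lie within $c\lambda^{-1/10}$ of the edges of the faces. The beams miss them if $c$ is small.

Now consider one face. Let $b$ denote its other cubes, let $\Psi$ collect all passages of beams through it, and let $v$ and $M_0$ belong to the stations just before these passages. Put $\Gamma=J\Psi^*b$. Give the variables $s$ of this face the sources and the matrix
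$$b'=b-v\Gamma,\qquad \Gamma^*(M_0+m(t))\Gamma-\kappa^{-1}I .\tag{3.4}$$
Notice that $\Psi^*b'=0$ and $b^*\Psi=\Gamma^*J$. Let $\mathcal S_1$ consist of these modified barriers and of the mirrors at the *ends* of the blocks only.

We claim that $\mathcal S_1$ is stable. We treat the homogeneous equations; right-hand sides enter each identity below with tempered factors. Since $\Psi^*b'=0$, the amplitude is conserved from one end of a block to the other. By (3.3) it lies in $L_+\cap L_-=\{0\}$. Thus the amplitude before and after each wall passage is zero.

Put $c=\Gamma s$. Applying (3.2) with $a_-=0$ and $z=-c$ gives $v^*u=(M_0+J/2)c$. The equation for $s$ becomes
$$b^*(u+\Psi\gamma)=\kappa^{-1}s,\qquad\text{where}\quad J(\gamma+c/2)=m(t)c .$$
The last relation means that $\gamma\in L_-$ and $\gamma+c\in L_+$.

Add $(\zeta-\zeta')\Psi\gamma$ to $u$, where $\zeta$ and $\zeta'$ are the two stations of the passage. Give these stations the variables $-(\gamma+c)$ and $\gamma$. Their pairs of amplitudes are then $(0,\gamma+c)$ and $(\gamma,0)$, and both satisfy (3.3). We have obtained a solution of $\mathcal S_0$. Its stability controls $s$, hence $\gamma$, and hence $u$. This proves the claim.

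*Step 3: removing most of the wall.* In the tangential phase space of a face, call a point *bad* if it is within $C\lambda^{-1/10}$ of the glancing set, or of the projection of a unit covector that is $C\lambda^{-1/10}$-close to $\mathfrak S$.

The bad set has measure $O(\lambda^{-1/30})$. Indeed, crossing angles below $\lambda^{-1/40}$ contribute $O(\lambda^{-1/20})$. Other bad rays are $O(\lambda^{-3/40})$-close to $\mathfrak S$ and do not return to the face for a time $c\lambda^{-1/40}$. They contribute $O(\lambda^{-1/20}/\rho)$.

The barrier has $O(\lambda^{1/100})$ layers of cubes. By (F1), there is a subspace of variables $s$, of codimension $O(\lambda^{d-1-1/50})$, on which $bs$ is negligible over the bad set.

For such $s$, solve $\hat Pp=b's$ as follows. The elliptic part is removed by a parametrix. The rest is microlocalized on passages of blocks and their reversals, and we solve for it forward by (F2). The outgoing solution is a combination of beams. For $v\Gamma s$ this holds by definition, and for $bs$ it follows from (F1). Since $\Psi^*b's=0$, this combination vanishes.

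Hence $p$ is supported within $O(\lambda^{-1/5})$ of the cubes of this face. It meets neither the end mirrors nor the corresponding sources of the other faces. Operation (O1) removes the sources of our subspace. It adds a $t$-independent matrix to (3.4), whose derivative is at least $c\lambda^{-2}$. So (O2) eliminates these variables for most $t$.

*Step 4: conclusion.* The mirrors on $\mathcal B_0$ are eliminated in the same way, using Lemma 2.2(1) and $m'\ge1/8$. Their functions $p$ pair negligibly with the mirrors on $\mathcal B_1$ and with those of other tubes.

The mirrors on $\mathcal B_1$ are the groups of main variables. The bound (3) follows from (F1) and Lemma 3.2(2). There remain $O(\lambda^{d-1-1/50})$ wall variables per period. We move their sources into $\Omega$ by Lemma 2.2(2) and (O1). None of these operations changes an entry of $M$ between two main variables. ∎

**Corollary 3.3.** *For $u\perp\mathcal E$, this system satisfies (3.1) with $P$ in place of $\hat P$. The same holds for any stable system with property (1).*

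*Proof.* By Lemma 2.2(1), $Zu\approx\hat Pp$, where $p=\sum p_i$ is microlocalized near $\mathcal Z_{5w}$. Then $v^*p\approx0$ and $\hat P(u-p)\approx Pu$. Thus (3.1) bounds $u-p$ and $z$, and therefore $Pp$. This bounds each $P_ip_i$. Since $u\perp\mathcal E$, it also bounds the component of $p_i$ in the spectral subspace $|P_i|\le c_0$. These two bounds control $p_i$. ∎

## 4. Flat states as resonators

We now represent the variables $z$ by amplitudes of flat states.

Choose $r'<r_1$ with $\overline\Omega\subset U_{r'}$. Consider the circles in the tubes whose angular momentum exceeds $\cos r'$ in absolute value. An open cone of them passes through each point of $\overline\Omega$.

Take a circle in a compact subset of this family. By (F3), there are $c\lambda^{d-1}\rho^{4(d-1)}$ real orthonormal harmonics of degree $\ell$ microlocalized within $\rho^2$ of it. After a negligible change, they involve only $|m|\ge\ell\cos r'$. We call this collection a *register*. Its size is much larger than $\lambda^{d-1-1/50}$.

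By (F4), an element $f$ of a register is exponentially small outside $U_{r_1}$. Therefore $Pf=O(\varepsilon^3)$, and $f\in\mathcal E$ up to $O(\varepsilon^3)$. Registers of $C\rho^2$-separated circles are orthogonal up to negligible errors.

Suppose that the circle meets a ball of radius $C\rho$. Transporting $f$ along the circle by (F2), we find a tempered *readout* $\mathsf r\approx f-Pp$. It is supported in the doubled ball and microlocalized near the circle. Thus
$$\langle u,\mathsf r\rangle=\langle u,f\rangle+O(\lambda^C)\|Pu\|+O(\lambda^{-\infty})\|u\|.\tag{4.1}$$

**Lemma 4.1.** *There is a stable system with property (1) of Proposition 3.1, whose variables are assigned periodically to distinct elements of separated registers, such that:*

1. *each source is supported in a $C\rho$-ball that meets the circle of its variable;*
2. *if $M_{jk}\ne0$, then the circles of the variables $j$ and $k$ meet a common $C\rho$-ball centered in $\Omega$.*

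*Proof.* For each hypersurface of Proposition 3.1, choose a $C\rho^2$-separated net of circles transversal to it. Choose one more net in reserve, and keep all the nets separated from each other. At least $c\rho^{-3(d-1)}$ circles of the relevant net pass through each $\rho$-ball, and they carry $c(\rho\lambda)^{d-1}$ elements. A circle meets boundedly many disjoint $\rho$-balls centered on its hypersurface. So for small $\theta$ all main variables can be accommodated.

Collect the other variables of one period into a vector $z^0$. Its sources and its couplings are confined to a bounded part of $\Omega$, which we may take connected. Cover this part by $O(\rho^{-d})$ balls of radius $\rho$, and put a copy of $z^0$ into a reserve register through each ball. This is possible because $d<3(d-1)$.

Distribute the sources among the copies by a partition of unity. Assign each entry of $M$ to copies in a common ball. Finally, add $\lambda^{N'}|z'-z''|^2$ to the quadratic form for each pair of neighboring copies along a spanning tree. Eliminating the differences recovers the original system up to $O(\lambda^{C-N'})$. So the new system is stable for large $N'$. ∎

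Let $f=(f_j)$ be the assigned elements. Using readouts in the balls of the lemma, define the real symmetric periodic operators
$$B^0=\sum_j\bigl(v_j\mathsf r_j^*+\mathsf r_jv_j^*\bigr),\qquad B_2=\sum_{j,k}M_{jk}\,\mathsf r_j\mathsf r_k^* .$$
Each term is supported in a $C\rho$-ball.

Let $N$ be large. There are polynomially many eigenvalues $\mu$ of flat states. So we can choose $\tau\in[\varepsilon^2\lambda^{-N},2\varepsilon^2\lambda^{-N}]$ such that
$$|\mu+\tau|\ge\tau\lambda^{-C}\tag{4.2}$$
for all of them, with $C$ independent of $N$. Put
$$E=\lambda^2-\tau,\qquad Q=H-E .$$

**Proposition 4.2.** *Let $B_1\approx B^0$ be symmetric and periodic. Suppose that for all $\phi,\phi'\in\mathcal E$ of norm at most one,*
$$\langle B_1\phi,\phi'\rangle=O(\lambda^{-\infty})\bigl(\|Q\phi\|+\|Q\phi'\|+\varepsilon^2\bigr).\tag{4.3}$$
*If $N$ and $\lambda$ are large, then no operator of the form $Q+\varepsilon B_1+\varepsilon^2B_2+O(\varepsilon^2\lambda^{-\infty})$ annihilates a non-zero Bloch function.*

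*Proof.* Let $u$ be annihilated, with $\|u\|=1$. Write $u=\phi+u'$ with $\phi\in\mathcal E$ and $u'\perp\mathcal E$, and put $z=\varepsilon f^*u$. Since $\|Qu\|\le\lambda^C\varepsilon$, formula (4.1) gives
$$B_1u\approx\varepsilon^{-1}vz+\sum_j\mathsf r_j\langle u',v_j\rangle .$$
The sources are negligible against $\mathcal E$, and $\mathcal E$ is invariant under $Q$ up to $O(\varepsilon^3)$. Projecting the equation onto $\mathcal E$ and its complement, we get
$$\|Q\phi\|+\|Pu'+vz\|=O(\lambda^{-\infty})(\varepsilon+\|u'\|).$$
Also $\|Q\phi\|\le\lambda^C\varepsilon$. Pairing the equation with $f$ and using (4.3), we get
$$\tau f^*u+\varepsilon(v^*u'+Mz)=\varepsilon\,O(\lambda^{-\infty})(\varepsilon+\|u'\|).\tag{4.4}$$
Corollary 3.3 now gives $\|u'\|+|z|\le\varepsilon\lambda^{C-N}$. In particular, $|f^*u|\le\lambda^{C-N}$.

Finally, pair the equation with a flat state $\phi'$ of eigenvalue $\mu$. By (4.1) and (4.3),
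$$(\mu+\tau)\langle u,\phi'\rangle=-\varepsilon\langle v^*u'+Mz,\,f^*\phi'\rangle+O(\lambda^{-\infty})\bigl(\varepsilon^2+|\mu+\tau|\bigr).$$
By (4.4), the first term on the right is $O(\tau\lambda^{C-N})$. Then (4.2) gives $\langle u,\phi'\rangle=O(\lambda^{C-N})$. All the exponents $C$ are independent of $N$. For large $N$ we conclude that $\|u\|<1$, a contradiction. ∎

## 5. Replacing operators by potentials

It remains to imitate $\varepsilon B_1+\varepsilon^2B_2$ by a potential. We work in $U_{r_1}\setminus\overline U_{r_2}$, where $Q=\Delta_{S^d}-E$. A *solution* means a local solution of $Q\psi=0$. A solution normalized in a ball of radius $\delta$, where $\lambda^{-C}\le\delta\le C\rho$, extends holomorphically to radius $c\delta$ with the bound $\lambda^Ce^{C\lambda\delta}$.

In stereographic coordinates centered at a given point, $Q$ has a real fundamental solution that depends only on the distance:
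$$G(x,x')=A_0(x,x')|x-x'|^{2-d}+A_1(x,x')\log|x-x'| .$$
For odd $d$ we have $A_1=0$, and we put $A=A_0$. For even $d$ we put $A=A_1$; then $|A(0,0)|\asymp\lambda^{d-2}$. For $|x|,|x'|\le\lambda^{-2}$ these coefficients are holomorphic and tempered, and $|A|\ge c$. The operator $G$ is tempered on $C\rho$-balls.

### 5.1. A point scatterer

Let $\mathcal D$ be the ball of radius $\lambda^{-C_0}$ about the origin, where $C_0\ge2$ is fixed. We call a potential $q$ and an operator $\mathsf K$ on $L^2(\mathcal D)$ *equivalent* if the null functions of $Q+q$ and of $Q+\mathsf K$ near $\overline{\mathcal D}$ agree outside $\mathcal D$.

**Lemma 5.1.** *Let $k\ge1$ and $2k+d\le K\le\lambda$ be integers, with $K$ large, and let $L\ge\log^2\lambda$. Put $\Lambda=\exp C(kL+K\log\lambda)$. Consider a real symmetric form*
$$\mathsf A(\psi,\psi')=\sum_{|\alpha|,|\beta|\le k}\mathsf A_{\alpha\beta}\,\partial^\alpha\psi(0)\,\partial^\beta\psi'(0),\qquad|\mathsf A_{\alpha\beta}|\le\eta\le\Lambda^{-3},$$
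*on the solutions in $\mathcal D$, extended by zero to their orthogonal complement. Then there is a real Gevrey potential $q$, supported in $\mathcal D$ and equivalent to a real symmetric operator $\mathsf K$, such that*
$$\|q\|_{C^n}\le C_n(\eta\Lambda)^{1/2}e^{3nL},\qquad\|\mathsf K-\mathsf A\|\le\eta^2\Lambda^2+\eta\Lambda e^{-KL/2}+e^{-\lambda}.$$

*Proof.* Put $\delta=e^{-L}$, and absorb the volume density into the potentials. For $|y|\le\delta$ and $\delta^{-3}\le|\xi|\le2\delta^{-3}$, consider the bump
$$\beta_{y,\xi}(x)=\exp(-|x-y|^2/\delta^4)\cos(\xi\cdot x),$$
with a radial Gevrey cutoff at $|x-y|=\delta^{3/2}$. Its second-order effect on solutions is the form
$$F_{y,\xi}(\psi,\psi')=-\langle\beta_{y,\xi}\psi,\,G\beta_{y,\xi}\psi'\rangle .$$
In the variables $(y/\delta,\ \xi/|\xi|,\ \delta^{-3}/|\xi|)$, choose a net of mesh $K^{-C}$ whose centers $y$ are $\delta K^{-C'}$-separated. The corresponding bumps $\beta_\nu$ have disjoint supports. We also use *slow* potentials $\chi_0(x/\delta)p(x/\delta)$, where $\chi_0\geq 0$ is a fixed Gevrey bump and $p$ is a polynomial of degree at most $K$.

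*Step 1.* We claim that, up to $\eta\Lambda\delta^{K/2}$ in norm,
$$\mathsf A=\langle q_0\,\cdot\,,\cdot\,\rangle+\sum c_\nu F_\nu,\qquad c_\nu\ge0,\tag{5.1}$$
where $q_0$ is slow, and its coefficients and $\sum c_\nu$ are at most $\eta\Lambda$.

By the bipolar theorem, it suffices to prove the following. Let $T(x,x')$ be a real symmetric trace class tensor of solutions, with $\|T\|_1\le\delta^{-K/2}$. Suppose that $F_\nu(T)\le1$ for all $\nu$, and that $T(x,x)$ pairs to at most $1$ with every slow potential whose coefficients are bounded by $1$. Then the derivatives of $T$ at the origin, of order at most $2k$, are bounded by $\exp C(kL+K\log\lambda)$.

On the scale $\delta$, a Taylor expansion to order $K$ has remainder at most $\lambda^{CK}\delta^{K-C}\|T\|_1\le1$. Hence the Taylor coefficients of $T(\delta x,\delta x)$ have $\ell^1$-norm at most $\lambda^{CK}$.

The average of $T$ over simultaneous rotations has the form
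$$\overline T=\sum_l t_l\,R_l(|x|)R_l(|x'|)\,\mathcal P_l\Bigl(\frac{x\cdot x'}{|x||x'|}\Bigr).$$
Here the $\mathcal P_l$ are the zonal polynomials, with $|\mathcal P_l|\le \mathcal P_l(1)=1$. The regular radial solutions satisfy $R_l(r)=r^l(1+O(\lambda^2r^2))$ for complex $|r|\le1/\lambda$, uniformly in $l$. Restricting to the diagonal and using a Neumann series gives $\sum|t_l|\delta^{2l}\le\lambda^{CK}$. So the mean of $F_{y,\xi}(T)$ over all $(y,\xi)$, which depends only on $\overline T$, is $O(\lambda^{CK})$.

Write $x,x'=X\pm\mathsf z/2$. The product of the two Gaussians equals
$$\exp(-2|X-y|^2/\delta^4)\,\exp(-|\mathsf z|^2/(2\delta^4)).$$
In $F_{y,\xi}(T)$ we may drop the cutoffs and the term that oscillates in $X$. Expand $TA_0$, $TA_1$ and the second Gaussian to order $K$. For a spherical harmonic $Y_l$, the Fourier transform of $|\mathsf z|^\gamma Y_l$ is
$$i^{-l}\,2^{\gamma+d}\pi^{d/2}\,\frac{\Gamma((l+\gamma+d)/2)}{\Gamma((l-\gamma)/2)}\,|\xi|^{-\gamma-d}\,Y_l .\tag{5.2}$$
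Consequently $F_{y,\xi}(T)$ is, up to $O(1)$, a polynomial of degree $O(K)$ in the variables of the net. It is bounded above on the net, and its mean is $O(\lambda^{CK})$. The Markov and Nikolskii inequalities then give $|F_{y,\xi}(T)|\le\lambda^{CK}$ everywhere. A bound of the same form holds for the coefficient of each power of $\delta^{-3}/|\xi|$.

For odd $d$, none of the multipliers (5.2) that occur vanishes. For even $d$, they vanish exactly when $l\le\gamma$. These are precisely the harmonics that occur in the logarithmic term, whose multipliers are the non-zero $\gamma$-derivatives of (5.2). In either case, the multipliers belonging to $TA$ have size at least $K^{-CK}$. We can therefore read off the $\mathsf z$-Taylor coefficients of the term containing $TA$. Those of order $j\le2k$ are at most $\lambda^{CK}\delta^{-C(j+1)}$.

Dividing by the Gaussian in $\mathsf z$ preserves bounds of this form. On polynomials of degree $K$ in $|y|\le\delta$, the normalized Gaussian average in $X$ is $I+O(K^C\delta^2)$, so it can be inverted. Markov's inequality in $y$ and division by $A$ now give the required bound. This proves (5.1).

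*Step 2.* Put $q=q_0+\sum\sqrt{c_\nu}\,\beta_\nu$. Expand the scattering form $\langle q(I+Gq)^{-1}\psi,\psi'\rangle$ in its Born series.

Consider the terms of order at most three. If some bump occurs exactly once, integrate by parts in its variable. If one bump occurs three times, integrate by parts in the simultaneous translation of all variables. In the first case, the variables of any factors $q_0$ are translated along with that of the bump, except in cubic terms containing $q_0$, which are simply $O(\eta^2\Lambda^2)$. The frequency exceeds the inverse scale of the amplitude by a power of $1/\delta$. So the oscillatory terms are $O(\exp(-\delta^{-c}))=O(e^{-2\lambda})$.

Apart from (5.1), the rest of the series is $O(\eta^2\Lambda^2)$, after $C$ is increased. Let $\mathsf T$ represent the scattering form on solutions and vanish on their complement. Put $\mathsf K=\mathsf T(I-G\mathsf T)^{-1}$. The null functions of $Q+q$ and of $Q+\mathsf K$ are
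$$\psi-Gq(I+Gq)^{-1}\psi\qquad\text{and}\qquad\psi-G\mathsf T\psi .$$
They agree at points $x\notin\overline{\mathcal D}$, because $G(x,\cdot)$ is then a solution in $\mathcal D$. ∎

### 5.2. Assembling the scatterers

We need two observations.

First, let $X$ be a real symmetric operator in a $C\rho$-ball. Let $\mathcal J_kX$ be the form obtained by replacing both arguments by their Taylor polynomials of degree $k$. On solutions normalized in a sufficiently larger $C'\rho$-ball, it differs from $X$ by at most $\|X\|e^{C\lambda\rho}2^{-k}$. Let $X^{(k)}$ be the operator in that larger ball which equals $\mathcal J_kX$ on pairs of solutions, and whose other blocks are those of $X$.

Second, suppose that a real symmetric operator $X$ in a ball has zero form on solutions. Then
$$X=QY+Y^*Q,\qquad Y=\tfrac12G(I-\Pi)X(I+\Pi),\tag{5.3}$$
where $\Pi$ is the orthogonal projection onto solutions. The operator $Y$ is supported in the same ball, because $G$ maps a source orthogonal to all solutions to a function vanishing outside it.

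**Proposition 5.2.** *There are an operator $B_1$ as in Proposition 4.2 and a real periodic Gevrey potential $q$ with the following properties. The potential is supported in $U_{r_1}\setminus\overline U_{r_2}$ and is negligible in every $C^n$. Every non-zero Bloch solution of $(Q+q)u=0$ yields one for an operator*
$$Q+\varepsilon B_1+\varepsilon^2B_2+O(\varepsilon^2\lambda^{-\infty}).$$

*Proof. Step 1: the operator $B_1$.* Take a term $X=v_j\mathsf r_j^*+\mathsf r_jv_j^*$ of $B^0$, and use analytic coordinates near its ball. Measure frequencies in units of $\lambda$.

By Lemma 2.3 and (F4), the frequencies of flat states near the ball lie within $10w$ of $\pm e_i$, up to errors $O(\exp(-c\lambda^{1-\sigma}))$. Here the $e_i$ are the directions of the axes passing within $4w$. The frequency of $\mathsf r_j$ is also of this kind. The frequency of $v_j$ is almost a unit vector, and it is at distance more than $100w$ from every $\pm e_i$, since it lies outside $\mathcal Z_{W/2}$.

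The $e_i$ are almost orthogonal. So a sum of three vectors $\pm e_i$ can have length close to one only if two of them cancel. Hence the total frequency of the kernel of $X$ is separated from all sums of two frequencies of flat states.

Choose a real measure $\nu'$ of tempered mass, supported on the points of a grid of mesh $c/\lambda$ in a small fixed ball. We require its Fourier transform to be $1$ near those sums and $0$ near the total frequency of $X$, up to $O(e^{-c\lambda})$. A band-pass kernel multiplied by a truncated Gaussian $e^{-\lambda|y|^2}$ has these properties. Let $\nu$ be the unit mass at the origin minus $\nu'$, and let $X_y$ be the translate of $X$ by $y$. With $k=\lfloor\lambda^{1-7\sigma}\rfloor$, define
$$B_1=\sum_X\sum_y\nu(y)\,X_y^{(k)} .$$
Then $B_1\approx B^0$.

It suffices to check (4.3) for two flat states $\phi$ and $\phi'$. The function $\sum_y\nu(y)\phi(x+y)\phi'(x'+y)$ is $O(\exp(-c\lambda^{1-\sigma}))$ on the ball, and is holomorphic with the bound $e^{C\lambda\rho}$. By the three-ball inequality,
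$$\sum_y\nu(y)\,\mathcal J_kX_y(\phi,\phi')=O(\varepsilon^3).$$
Next, $X_y^{(k)}-\mathcal J_kX_y$ vanishes on pairs of solutions, and it is $O(e^{-ck})$ on functions with the above holomorphic bound. Locally, $\phi$ differs from a solution by $GQ\phi$, which is such a function multiplied by the eigenvalue of $Q$. This proves (4.3).

*Step 2: the first order.* The centers of the Taylor expansions may be moved by $\rho$. So we can assume that all their translates are $3\lambda^{-C_0}$-separated. Apply Lemma 5.1 to each form $\varepsilon\nu(y)\mathcal J_kX_y$, with
$$K=\lfloor\lambda^{1-4\sigma}\rfloor,\qquad L=\lambda^{3\sigma}.$$
Then $\Lambda\le\Lambda_1:=\exp(C\lambda^{1-4\sigma}\log\lambda)=\varepsilon^{-o(1)}$, and $e^{-KL/2}\ll\varepsilon^2$.

Let $\mathsf K_1$ be the sum of the resulting operators. By (5.3),
$$\mathsf K_1=\varepsilon(B_1+QY_1+Y_1^*Q)+O(\varepsilon^2\Lambda_1^C).$$
Therefore
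$$(I-\varepsilon Y_1)^*(Q+\mathsf K_1)(I-\varepsilon Y_1)=Q+\varepsilon B_1+\varepsilon^2D_1 .$$
The operators $Y_1$, $QY_1$ and $D_1$ have norms at most $\Lambda_1^C$, and their kernels are supported within $C\rho$ of the diagonal.

*Step 3: the second order.* Write $B_2-D_1$ as a sum of polynomially many symmetric operators $X$ in $C\rho$-balls, with new separated centers. Apply Lemma 5.1 to each $\varepsilon^2\mathcal J_kX$, now with
$$k=\lfloor\lambda^{1-7\sigma/2}\rfloor,\qquad K=\lfloor\lambda^{1-3\sigma}\rfloor,\qquad L=\log^2\lambda .$$
Again $\Lambda=\varepsilon^{-o(1)}$. Both $\Lambda_1^Ce^{C\lambda\rho}2^{-k}$ and $\Lambda_1^C\Lambda e^{-KL/2}$ are negligible. So the new operators add up to
$$\mathsf K_2=\varepsilon^2(B_2-D_1+QY_2+Y_2^*Q)+O(\varepsilon^2\lambda^{-\infty}),$$
where $Y_2$ and $QY_2$ have norms $\varepsilon^{-o(1)}$.

Let $q$ be the periodic sum of all the potentials from Steps 2 and 3. Its $C^n$-norms are at most $\varepsilon^{1/2-o(1)}$. Since the scatterers are disjoint, a Bloch solution for $Q+q$ gives one for $Q+\mathsf K_1+\mathsf K_2$. It is non-zero by unique continuation. Congruence by the invertible operator $I-\varepsilon Y_1-\varepsilon^2Y_2$ brings $Q+\mathsf K_1+\mathsf K_2$ to the required form. ∎

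## 6. Spectra of the periodic operators

We can now put the pieces together.

**Theorem 6.1.** *Let $d\ge3$.*

1. *There are a $\mathbb Z^d$-periodic $C^\infty$ metric $g$ on $\mathbb R^d$ and a real periodic $V\in C^\infty$ such that the spectrum of $\Delta_g+V$ has infinitely many gaps.*
2. *For every lattice in $\mathbb R^d$ there is a periodic, real, symmetric, positive definite matrix $A(x)$ of class $C^\infty$ such that the spectrum of $-\operatorname{div}A\nabla$ in $L^2(\mathbb R^d)$ has infinitely many gaps.*

*In particular, neither spectrum contains a half-line.*

*Proof.* Let $V$ be admissible and $\lambda$ large. By Propositions 4.2 and 5.2, the operator with potential $V+t_0\chi+q$ has no Bloch solution at the energy $E=\lambda^2-\tau$. By Floquet theory, $E$ belongs to its resolvent set. The new potential vanishes on $U_{r_2}$, and it tends to $V$ in $C^\infty$ as $\lambda\to\infty$. So it is again admissible.

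Starting from $V_0$, we obtain admissible potentials $V_n$ and energies $E_n>n$ at distances $d_n>0$ from the spectra of $\Delta_g+V_n$. We can require that
$$\|V_{n+1}-V_n\|_{C^n}\le2^{-n-1}\min(1,d_1,\dots,d_n).$$
The limit $V$ is smooth, and $\|V-V_n\|_\infty\le d_n/2$ for $n\ge1$. Hence every $E_n$ lies in the resolvent set of $\Delta_g+V$. Since the spectrum is unbounded above, claim (1) follows.

Let $\psi_0>0$ be the periodic ground state of this operator, with eigenvalue $E_0$. Division by $\psi_0$ turns $\Delta_g+V-E_0$ into the operator of the form
$$\int|\nabla u|_g^2\,\psi_0^2\,d\mathrm{vol}_g\qquad\text{in }L^2(\psi_0^2\,d\mathrm{vol}_g).$$
By Moser's theorem [Mo], a diffeomorphism of the torus isotopic to the identity maps this measure to a multiple of the Lebesgue measure. In the new coordinates the operator is $-\operatorname{div}A\nabla$. A linear change of variables gives any lattice, which proves (2). ∎

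## 7. Final remarks

- By [PS], smooth periodic lower-order perturbations of the Laplacian have finitely many gaps. Theorem 6.1 shows that the assumption of a constant principal part cannot be dropped, in particular in the physical dimension three.

- The gaps persist on every quotient of $\mathbb R^d$ by a subgroup of periods. As for the nano-tubes of [KP], the dispersion relation of the quotient is a restriction of the original one.

- The metric is far from flat, and the proof gives no lower bound for the lengths of the gaps. It says nothing about generic or real-analytic coefficients. The case $V=0$ and the Maxwell operator are not covered.

## References

[ABD] A. Avila, J. Bochi, D. Damanik, *Cantor spectrum for Schrödinger operators with potentials arising from generalized skew-shifts*, Duke Math. J. 146 (2009).

[AGQ] H. Ammari, Y. Gao, J. Qiu, *The Maxwell Bethe–Sommerfeld problem I: Thin-layer induction and results for planar TE modes*, arXiv:2611.20188.

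[CS] M. Camar-Eddine, P. Seppecher, *Closure of the set of diffusion functionals with respect to the Mosco-convergence*, Math. Models Methods Appl. Sci. 12 (2002).

[ET] P. Exner, O. Turek, *Periodic quantum graphs from the Bethe–Sommerfeld perspective*, J. Phys. A 50 (2017).

[Hi] M. Hirsch, *On imbedding differentiable manifolds in Euclidean space*, Ann. of Math. 73 (1961).

[Ki] R. Kirby, *Stable homeomorphisms and the annulus conjecture*, Ann. of Math. 89 (1969).

[KP] P. Kuchment, O. Post, *On the spectra of carbon nano-structures*, Comm. Math. Phys. 275 (2007).

[Ku] P. Kuchment, *An overview of periodic elliptic operators*, Bull. Amer. Math. Soc. 53 (2016).

[Ma] A. Martinez, *An Introduction to Semiclassical and Microlocal Analysis*, Springer, 2002.

[Mo] J. Moser, *On the volume elements on a manifold*, Trans. Amer. Math. Soc. 120 (1965).

[Pa] L. Parnovski, *Bethe–Sommerfeld conjecture*, Ann. Henri Poincaré 9 (2008).

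[Po] O. Post, *Periodic manifolds with spectral gaps*, J. Differential Equations 187 (2003).

[PS] L. Parnovski, A. V. Sobolev, *Bethe–Sommerfeld conjecture for periodic operators with strong perturbations*, Invent. Math. 181 (2010).

[SA] J. Schenker, M. Aizenman, *The creation of spectral gaps by graph decoration*, Lett. Math. Phys. 53 (2000).

[SZ] J. Sjöstrand, M. Zworski, *Quantum monodromy and semi-classical trace formulae*, J. Math. Pures Appl. 81 (2002).

[We] A. Weinstein, *Asymptotics of eigenvalue clusters for the Laplacian plus a potential*, Duke Math. J. 44 (1977).

[Zw] M. Zworski, *Semiclassical Analysis*, Amer. Math. Soc., 2012.
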